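\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{pro}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem*{Ghys}{Theorem (Ghys)}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[Finite orbits for nilpotent analytic actions]{Finite orbits for nilpotent analytic actions\\ in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{37C25, 37C85, 32B20, 55M20, 03C64}
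\keywords{finite orbit, nilpotent group, analytic diffeomorphism, fixed point index, subanalytic set, o-minimality}

\begin{abstract}
We prove that a finitely generated nilpotent group of real analytic diffeomorphisms of a compact manifold of non-zero Euler characteristic has a finite orbit, whatever the dimension. More generally there is a finite orbit in every compact invariant subanalytic set of non-zero Euler characteristic. The proof goes through a localization theorem for a single analytic map: a component of the fixed point set with non-zero index contains a compact subanalytic set of non-zero Euler characteristic that is preserved by a finite index subgroup of the centralizer.
\end{abstract}

\maketitle

\section{Introduction}

In 1953 Fuller proved that a homeomorphism of a compact polyhedron of non-zero Euler characteristic has a periodic point \cite{fuller}. The analogous problem for several commuting maps, or for a nilpotent group, has been studied mostly on surfaces. Lima \cite[1964]{lima} found fixed points for the actions of $\R^k$ on compact surfaces of non-zero Euler characteristic, and Plante \cite[1986]{plante} did so for connected nilpotent Lie groups. For discrete groups, Bonatti \cite[1989]{bo89} obtained a common fixed point for commuting diffeomorphisms of $\mathbb{S}^2$ that are $C^1$-close to the identity, and Druck-Fang-Firmo \cite[2002]{dff} extended this to nilpotent groups. Firmo-Rib\'on-Velasco \cite[2013]{frv} treated nilpotent groups of the plane whose generators are Lipschitz-close to the identity. They also placed a fixed point in every invariant non-separating continuum, as Cartwright and Littlewood \cite[1951]{cl} had done for one homeomorphism.

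Far from the identity there may be no global fixed point, and one looks for finite orbits. For finitely generated groups of $C^1$-diffeomorphisms of the sphere they were found by Franks-Handel-Parwani \cite[2007]{fhp} in the abelian case and by Rib\'on \cite[2012]{ribon1} in the nilpotent case. Rib\'on also dealt with surfaces of negative Euler characteristic \cite[2021]{ribon2}. The real analytic case on the sphere had been settled earlier \cite[1993]{ghys}.

\begin{Ghys}
A finitely generated nilpotent group of real analytic diffeomorphisms of $\mathbb{S}^2$ has a finite orbit and is metabelian.
\end{Ghys}

All these results rely on the low dimension. Beyond surfaces, the closest published result is due to Bonatti \cite[1992]{bo92}: two commuting analytic vector fields on a closed $4$-manifold of non-zero Euler characteristic have a common zero, and a local version holds in dimension $3$. Partial results in lower regularity on $3$-manifolds can be found in \cite{bs,abs}. Bonatti and Santiago \cite{bs} describe the problem, for diffeomorphisms as well as for flows, as wide open from dimension three on. We know of no earlier result giving a common periodic point for two arbitrary commuting analytic diffeomorphisms of $\mathbb{S}^4$.

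We denote by $\chi$ the Euler characteristic and by $\Fix(f)$ the fixed point set of $f$. Analytic means real analytic. The purpose of this paper is to remove the restriction on the dimension for analytic actions. Our main theorem is the following.

\begin{theo}\label{main}
Let $G$ be a finitely generated nilpotent group of analytic diffeomorphisms of an analytic manifold $M$. If $Z\subset M$ is a compact $G$-invariant subanalytic set and $\chi(Z)\neq0$, then $G$ has a finite orbit in $Z$. In particular $G$ has a finite orbit if $M$ is compact and $\chi(M)\neq 0$.
\end{theo}

The manifold may have boundary, provided that the diffeomorphisms extend analytically across it. Thus finitely many commuting analytic diffeomorphisms of an even dimensional sphere, or of a closed ball, have a common periodic point. When $Z$ is contractible, the theorem is a statement of Cartwright-Littlewood type for subanalytic continua in any dimension.

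Let $Z\subset\R^N$ be a compact subanalytic set. A map $f:Z\to Z$ is \emph{analytic} if it is the restriction of an analytic map from a neighborhood of $Z$ to $\R^N$. We denote by $\Aut(Z)$ the group of analytic bijections of $Z$ with analytic inverse, and by $\mathcal{C}(f)$ the subgroup of those that commute with $f$. The set $Z$ is triangulable and $\Fix(f)$ has finitely many connected components. Each component $K$ has a fixed point index $\ind(f,K)$, and the sum of these indices is the Lefschetz number $\Lambda(f)$ (cf. \cite[Chapter VII]{dold}). Theorem \ref{main} is a consequence of the next result.

\begin{theo}\label{local}
Let $Z\subset\R^N$ be a compact subanalytic set and $f:Z\to Z$ an analytic map. Let $K$ be a connected component of $\Fix(f)$ with $\ind(f,K)\neq0$. Then there is a compact subanalytic set $A\subset K$ such that $\chi(A)\neq0$ and $A$ is invariant by a finite index subgroup of $\mathcal{C}(f)$.
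\end{theo}

In general one cannot take $A=K$, since a circle of fixed points can have non-zero index (Appendix \ref{ap:ex}). The local index has been expressed as a weighted Euler characteristic under additional hypotheses, by Goresky-MacPherson \cite[1993]{gm} for weakly hyperbolic maps, and by Behrend \cite[2009]{behrend} in the related setting of complex symmetric obstruction theories. Theorem \ref{local} provides no formula, but it requires nothing of $f$ along $K$.

We obtain a discrete counterpart of Bonatti's local theorem, and an extension of the algebraic half of Ghys' theorem.

\begin{cor}\label{cor:block}
In the setting of Theorem \ref{local}, let $G$ be a finitely generated nilpotent subgroup of $\mathcal{C}(f)$. Then some point of $K$ has finite $G$-orbit.
\end{cor}

\begin{cor}\label{cor:length}
Let $M$ be a closed connected analytic $n$-manifold with $\chi(M)\neq0$. Every finitely generated nilpotent group of analytic diffeomorphisms of $M$ has a finite index subgroup of derived length at most $n$.
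\end{cor}

Analyticity enters through o-minimality and is essential to the method. We prove nothing about $C^\infty$ actions, and we obtain no bound on the cardinality of the finite orbit.

\section{Outline of the proof of Theorem \ref{main}}

Choose a central element $f$ of $G$ of infinite order. After replacing it by a power we have $\Lambda(f)\neq0$. Theorem \ref{local} then provides a set $A$ of non-zero Euler characteristic on which a finite index subgroup of $G$ acts, and on which $f$ acts trivially. We conclude by induction (section \ref{sec:nil}).

In order to prove Theorem \ref{local}, suppose that no such set $A$ exists in $K$. We will build a homeomorphism $\varphi$ of $Z$, isotopic to the identity by a small isotopy, such that the equation $f(z)=\varphi(z)$ has no solution near $K$. This gives $\ind(f,K)=0$.

Let $\delta$ be small. Roughly speaking, a point $z$ is \emph{slow} if the $j$th difference of the sequence $z,f(z),f^2(z),\ldots$ is $O(\delta^j)$ for every $j\leq N+1$. This notion is preserved by the centralizer of $f$. We let $\delta$ drift with time as the derivative of an iterated logarithm, and we establish three facts.

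\begin{itemize}
\item If $\varphi$ comes from a vector field along which the rescaled differences vary slowly, then every solution of $f(z)=\varphi(z)$ is slow. Such vector fields exist, because the conditions on them are convex and can be met at each point (Lemma \ref{drift}).
\item A slow point is displaced only by $o(\delta)$ (Lemma \ref{still}). The reason is that $N$ variables cannot produce $N+1$ independent orders of growth.
\item The slow points can be pushed along the strata of a stratification of $K$ that is invariant by the centralizer (Proposition \ref{sigma} and Lemma \ref{strat}).
\end{itemize}

Our assumption implies that this stratification carries a vector field without zeros (Lemma \ref{hopf}). We use it to choose $\varphi$ so that it displaces every slow point by an amount comparable to $\delta$. The first two facts then leave no room for a solution.

From now on \emph{subanalytic} means globally subanalytic, that is, definable in the structure $\R_{\rm an}$. For bounded sets of $\R^N$ this is the usual notion. \emph{Definable} means definable in $\R_{\rm an,exp}$. The results on these structures that we use are stated in Appendix \ref{ap:omin}.

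\section{Properties of subanalytic stratifications}

Let $Z\subset \R^N$ be a compact subanalytic set. A \emph{stratification} of $Z$ is a chain of compact subanalytic sets
$$Z=Z^N\supset Z^{N-1}\supset\cdots\supset Z^0\supset Z^{-1}=\emptyset$$
such that $Z^j-Z^{j-1}$ is empty or an analytic submanifold of dimension $j$. The connected components of these submanifolds are the \emph{strata}, and there are finitely many of them. We denote by $T_z$ the tangent space at $z$ of the stratum through $z$.

We always require Verdier's condition (w): every point of a stratum $S$ has a neighborhood $O$ and a constant $C$ such that
\begin{equation}\label{w}
\dist(v,T_y)\leq C\,|v|\,|y-x|\quad\text{for all } x\in S\cap O,\ y\in Z\cap O,\ v\in T_x .
\end{equation}

Given $\Sigma\subset Z\times(\R^N)^*$ we write $\Sigma_x=\{\xi\ ;\ (x,\xi)\in\Sigma\}$. We say that $\Sigma$ is \emph{isotropic} if every subanalytic $C^1$ arc $t\mapsto x(t)$ in $Z$ has a parameter $t$ such that $\xi(x'(t))=0$ for all $\xi\in\Sigma_{x(t)}$. We say that $\Sigma$ is \emph{invariant} by a subgroup $\Gamma$ of $\Aut(Z)$ if every $g\in\Gamma$ has an analytic extension such that
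$$\xi\in\Sigma_{g(x)}\ \Longrightarrow\ \xi\circ Dg(x)\in\Sigma_x .$$

\begin{lem}\label{strat}
Let $\Gamma$ be a subgroup of $\Aut(Z)$ and let $\Sigma$ be a subanalytic, isotropic and $\Gamma$-invariant set. Then $Z$ has a stratification such that every $Z^j$ is $\Gamma$-invariant and every $\xi\in\Sigma_x$ vanishes on $T_x$, for all $x\in Z$.
\end{lem}

\begin{proof}
Suppose that $Z^N,\ldots,Z^j$ have been defined, are invariant, and $\dim Z^j\leq j$. We remove from $Z^j$ the points that have a neighborhood in which
\begin{itemize}
\item[$(a)$] $Z^j$ is an analytic submanifold of dimension $j$;
\item[$(b)$] inequality \eqref{w} holds, with some constant, for $x\in Z^j$ and $y\in Z-Z^j$;
\item[$(c)$] every $\xi\in\Sigma_x$ vanishes on the tangent space of $Z^j$ at $x$.
\end{itemize}
Let $Z^{j-1}$ be the compact set that remains. Each of $(a)$ and $(b)$ fails on a subanalytic set of dimension less than $j$; see \cite{tamm} or \cite[Theorem 7.2]{bm} for $(a)$, and \cite{verdier,loi} for $(b)$. The set where $(c)$ fails is subanalytic too. Suppose that it has dimension $j$. Then in some subanalytic chart of $Z^j$ there are a coordinate field $\partial$ and an open set of points $x$ at which $\xi(\partial)\neq0$ for some $\xi\in\Sigma_x$. A coordinate arc in this open set contradicts isotropy. Hence $Z^{j-1}$ is subanalytic of dimension less than $j$.

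It remains to see that each $g\in\Gamma$ preserves the three conditions. It is bi-Lipschitz on $Z$, and it sends analytic submanifolds contained in $Z$ diffeomorphically onto analytic submanifolds. This gives $(a)$, and $(c)$ follows from the invariance of $\Sigma$. For $(b)$, take $v\in T_x$ and $v'\in T_y$ with $|v-v'|\leq C|v||y-x|$. Then $Dg(y)v'\in T_{g(y)}$ and
$$|Dg(x)v-Dg(y)v'|\leq C'|v||y-x|\leq C''|Dg(x)v|\,|g(y)-g(x)| .\qedhere$$
\end{proof}

A vector field $V:Z\to\R^N$ is \emph{rugose} if $V(z)\in T_z$ for all $z$, it is $C^\infty$ on each stratum, and every point of a stratum $S$ has a neighborhood $O$ and a constant $C$ such that
\begin{equation}\label{rug}
|V(y)-V(x)|\leq C|y-x|\quad\text{for all } x\in S\cap O,\ y\in Z\cap O .
\end{equation}
Rugose fields are continuous. The next lemma is due to Verdier \cite[\S4]{verdier}; we recall the proof.

\begin{lem}\label{rugose}
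Let $Z$ be stratified.
\begin{itemize}
\item[$(i)$] A rugose field on a closed union of strata extends to a rugose field on $Z$. In particular every vector of $T_z$ is the value at $z$ of a rugose field.
\item[$(ii)$] A time dependent field $\sum_a\theta_a(z,s)V_a(z)$, given by finitely many rugose fields $V_a$ and smooth functions $\theta_a$, generates an isotopy of $Z$ by homeomorphisms that preserve the strata.
\end{itemize}
\end{lem}

\begin{proof}
Let $V$ be rugose on a non-empty closed union of strata $B$. It suffices to extend it to a stratum $P$ of least dimension outside $B$. Take a smooth Whitney partition of unity $(\eta_a)$ on $\R^N-B$ and points $b_a\in B$ such that $|b_a-y|\leq C\dist(y,B)$ on the support of $\eta_a$. For $y\in P$ let $V(y)$ be the orthogonal projection of $\sum_a\eta_a(y)V(b_a)$ on $T_y$. If $x\in B$ and $\eta_a(y)\neq0$ then $|b_a-x|\leq(C+1)|y-x|$. So \eqref{rug} follows from its validity on $B$ and from \eqref{w}. For the last claim in $(i)$, start with a compactly supported field on the stratum $S$ of $z$, and extend it by zero to the other strata of dimension at most $\dim S$.

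In $(ii)$ we integrate on each stratum. By \eqref{rug} and Gronwall's inequality, near a compact piece of a trajectory $x(s)$ every other trajectory $y(s)$ satisfies
$$|y(s)-x(s)|\leq e^{C|s-s'|}|y(s')-x(s')| .$$
Hence no trajectory can reach another stratum in finite time, and trajectories depend continuously on their initial points in both directions of time.
\end{proof}

The following version of Hopf's theorem is in the spirit of the work of M.-H. Schwartz on stratified vector fields \cite{schwartz}.

\begin{lem}\label{hopf}
Let $K$ be a stratified compact subanalytic set. Suppose that every closed union of strata has zero Euler characteristic. Then $K$ carries a rugose field without zeros.
\end{lem}

\begin{proof}
No stratum is a point. Order the strata $P_1,\ldots,P_r$ by non-decreasing dimension, so that $K_i=P_1\cup\cdots\cup P_i$ is compact. Suppose that $V$ is a rugose field without zeros on $K_{i-1}$, and extend it to $K_i$. By continuity its zeros form a compact subset of $P_i$. After a compactly supported perturbation in $P_i$ they are finite in number and non-degenerate.

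For small $t>0$ the fixed points of the time $t$ map of $V$ are the zeros of $V$. This follows from the uniform continuity of $V$ away from the zeros, and from non-degeneracy near them. As $P_i$ is open in $K_i$, the Lefschetz-Hopf theorem shows that the sum of the indices of the zeros is $\pm\chi(K_i)=0$. The manifold $P_i$ is connected, so all the zeros lie inside a closed ball embedded in $P_i$. By Hopf's theorem we can remove them by changing $V$ in that ball. We conclude by induction on $i$.
\end{proof}

\section{Slow points of an analytic map}\label{sec:slow}

In this section $f:Z\to Z$ is an analytic map. We fix a stratification of $Z$ invariant by $\Aut(Z)$, given by Lemma \ref{strat} with $\Sigma=\emptyset$.

The real variable $s$ is always large. We put $L_0=s$, $L_{i+1}=\log L_i$ and
$$\lambda_i=L_iL_{i+1}\cdots L_N\quad(0\leq i\leq N),\qquad \delta=\frac1{\lambda_0}=\frac{dL_{N+1}}{ds}.$$
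The function $\delta$ decreases to $0$. Given a function $h(z,s)$ we define
$$h^+(z,s)=h(f(z),s+1),\qquad \Delta h=\frac{h^+-h}{\delta(s)} .$$
Let $u_0(z,s)=z$ and $u_j=\Delta^ju_0$. We have
\begin{equation}\label{uj}
u_j(z,s)=\sum_{i=0}^jc_{ji}(s)\,f^i(z),
\end{equation}
where the coefficients $c_{ji}$ are smooth and definable. This formula extends $u_j$ smoothly to the points $z$ of a neighborhood of $Z$.

\begin{defn*}
Let $m=N+1$. For $0\leq j\leq m$ we put
$$E_j(s)=\{z\in Z\ ;\ |u_i(z,s)|\leq2\ \text{ for } 1\leq i\leq j\}.$$
The points of $E_m(s)$ are the \emph{slow points} at time $s$.
\end{defn*}

These compact sets decrease with $j$, and $E_0(s)=Z$. They are a discrete analogue of approximate slow manifolds. We begin with two rules of calculus.

\begin{lem}\label{bounded}
Let $h$ be a bounded definable function of $s$ alone. Then $h'=o(\delta)$, and $\Delta^jh\to0$ as $s\to\infty$ for every $j\geq1$.
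\end{lem}

\begin{proof}
Write $h=H\circ L_{N+1}$. The function $H$ is bounded and definable. Its derivative has a limit at infinity, which must be $0$. Thus $h'=o(\delta)$. Since $\delta$ decreases, the mean value theorem gives $\Delta h\to0$. As $\Delta h$ is again bounded and definable, we can iterate.
\end{proof}

\begin{lem}\label{chain}
Let $\Psi$ be a smooth map on an open set $\Omega\subset\R^q$. For every $j\geq0$ there is a smooth map $\Psi_j$, defined on an open neighborhood of $\Omega\times\R^{qj}\times\{0\}$ in $\R^{q(j+1)}\times\R^{j+1}$, such that for every $\R^q$-valued function $h(z,s)$
$$\Delta^j(\Psi\circ h)=\Psi_j(h,\Delta h,\ldots,\Delta^jh,\ \delta,\Delta\delta,\ldots,\Delta^j\delta)$$
wherever the right hand side is defined.
\end{lem}

\begin{proof}
Let $Y_j$ be the argument of $\Psi_j$. We have $Y_j^+=Y_j+\delta\,\Delta Y_j$, and the entries of $Y_j$ and $\Delta Y_j$ are entries of $Y_{j+1}$. Starting with $\Psi_0=\Psi$, define
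$$\Psi_{j+1}(Y_{j+1})=\int_0^1D\Psi_j(Y_j+t\,\delta\,\Delta Y_j)\,\Delta Y_j\,dt$$
on the open set where the segment of integration lies in the domain of $\Psi_j$.
\end{proof}

By Lemma \ref{bounded} the entries $\delta,\ldots,\Delta^j\delta$ tend to $0$. Suppose that $h$ stays in a compact subset of $\Omega$ and that $\Delta h,\ldots,\Delta^jh$ stay bounded. Then for large $s$ the formula applies, with bounds on $\Psi_j$ and $D\Psi_j$ that do not depend on $s$.

The next lemma says that we can follow the sets $E_j(s)$ in time while keeping $u_0,\ldots,u_j$ almost constant.

\begin{lem}\label{drift}
Let $\epsilon>0$. For all large $s$, all $0\leq j\leq m$ and all $z\in E_j(s)$, there is $v\in T_z$ such that
$$|Du_i(z,s)(v,1)|\leq\epsilon\,\delta(s)\quad\text{for } 0\leq i\leq j .$$
\end{lem}

\begin{proof}
Fix $j$. The set of times $s$ at which the statement fails is definable. If it is unbounded then it contains a half line, and there is a definable curve $z(s)\in E_j(s)$ of points where the statement fails. For large $s$ this curve is $C^1$ and lies in one stratum. The functions $s\mapsto u_i(z(s),s)$, $0\leq i\leq j$, are bounded and definable, so their derivatives are $o(\delta)$. Thus $v=z'(s)$ satisfies the inequalities for large $s$, a contradiction.
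\end{proof}

The iterated logarithms were chosen for the sake of the following lemma.

\begin{lem}\label{still}
Let $c>0$. For all large $s$, every $z\in E_m(s)$ satisfies $|u_1(z,s)|<c$.
\end{lem}

\begin{proof}
Suppose not. Then there are a coordinate function $x$ of $\R^N$ and a definable curve $z(s)\in E_m(s)$ such that $\Delta x(z(s),s)$ is bounded away from $0$ for large $s$.

Let us say that a function $h(z,s)$ has \emph{order} $r$ if $\Delta^jh(z(s),s)$ is defined and bounded for large $s$ and $0\leq j\leq r$. We call it a \emph{unit} if moreover $h(z(s),s)$ is bounded away from $0$. By Lemma \ref{chain}, sums and products of functions of order $r$ have order $r$, and so do inverses of units of order $r$. Bounded definable functions of $s$ have every order. If $h$ has order $r\geq1$, then $\Delta h$ and $h^+=h+\delta\Delta h$ have order $r-1$.

Define subanalytic functions of $z$ alone, wherever the formulas make sense, by
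$$\ell_0=\frac1{x\circ f-x},\qquad \ell_{i+1}=\ell_0\,\frac{\ell_i\circ f-\ell_i}{\ell_i}.$$
We claim that $q_i=\ell_i/\lambda_i$ is a unit of order $N-i$ for $0\leq i\leq N$.

For $i=0$ we have $q_0=1/\Delta x$, and $\Delta x$ is a unit of order $m-1=N$. Suppose that the claim holds for some $i<N$. We have
$$\frac{\lambda_i'}{\lambda_i}=\sum_{k=i}^N\frac1{L_0\cdots L_k}\sim\frac1{L_0\cdots L_i}=\delta\,\lambda_{i+1}.$$
Hence $\Delta\lambda_i=e_i\lambda_i\lambda_{i+1}$, where $e_i(s)$ is definable and tends to $1$. From the identity $\ell_i\circ f-\ell_i=\delta\,(q_i^+\Delta\lambda_i+\lambda_i\Delta q_i)$ we obtain
$$q_{i+1}=\frac{q_0}{q_i}\Big(e_i\,q_i^++\frac{\Delta q_i}{\lambda_{i+1}}\Big).$$
So $q_{i+1}$ has order $N-i-1$. Since $\lambda_{i+1}\to\infty$, the quotient $q_{i+1}/q_0$ tends to $1$ along the curve. This proves the claim.

Apply the valuation inequality (Theorem \ref{valuation}) to the $N+1$ subanalytic functions $\ell_0,\ldots,\ell_N$ of $N$ variables. There are rational numbers $a_0,\ldots,a_N$, not all zero, such that $\prod_i|\ell_i(z(s))|^{a_i}$ stays between two positive constants. By the claim, the same is true of
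$$\prod_{i=0}^N\lambda_i^{a_i}=\prod_{k=0}^NL_k^{\,a_0+\cdots+a_k}.$$
This forces all the $a_i$ to vanish, a contradiction.
\end{proof}

We now look at the directions in which a slow point can be moved at a fixed time. For $v\in T_z$ and $\xi\in(\R^N)^*$ we put
$$\|v\|_{z,s}=\max_{0\leq j\leq m}|Du_j(z,s)(v,0)|,\qquad |\xi|_{z,s}=\max\{\xi(v)\ ;\ v\in T_z,\ \|v\|_{z,s}\leq1\}.$$
Notice that $\|v\|_{z,s}\geq|v|$. Hence $|\cdot|_{z,s}$ is a seminorm bounded above by the Euclidean norm.

\begin{defn*}
The \emph{characteristic set} $\Sigma$ of $f$ consists of the pairs $(x,\xi)\in Z\times(\R^N)^*$ for which there are sequences $z_k\to x$ in $Z$ and $s_k\to\infty$ such that
\begin{itemize}
\item $u_j(z_k,s_k)$ is bounded for $1\leq j\leq m$;
\item $|\xi|_{z_k,s_k}\to0$.
\end{itemize}
\end{defn*}

The second condition holds as soon as $|\xi_k|_{z_k,s_k}\to0$ for some sequence $\xi_k\to\xi$. The proof of isotropy below follows the classical argument for limits of conormal spaces (cf. \cite[\S8.3]{ks}).

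\begin{pro}\label{sigma}
The set $\Sigma$ is subanalytic, isotropic and invariant by $\mathcal{C}(f)$.
\end{pro}

\begin{proof}
Consider the following condition on $(x,\xi,R,\epsilon,s)$:
\begin{quote}
there is $z\in Z$ with $|z-x|<\epsilon$, $|\xi|_{z,s}<\epsilon$ and $|u_j(z,s)|\leq R$ for $1\leq j\leq m$.
\end{quote}
By \eqref{uj} it depends on $s$ only through the coefficients $c_{ji}(s)$, and it is a subanalytic condition on $x,\xi,R,\epsilon$ and those coefficients. By o-minimality it holds for arbitrarily large $s$ if and only if it holds for all large $s$. Theorem \ref{types} shows that the set of $(x,\xi,R,\epsilon)$ for which this happens is subanalytic. Now $(x,\xi)\in\Sigma$ if and only if there is $R$ such that it happens for every $\epsilon>0$. Hence $\Sigma$ is subanalytic.

Let us prove isotropy. Suppose that $x(t)$ is a subanalytic $C^1$ arc and that for every $t$ there is $\xi(t)\in\Sigma_{x(t)}$ with $\xi(t)(x'(t))\neq0$. By definable choice we can take $\xi(t)$, and the corresponding bound $R(t)$, definable. For each $t$, the infimum of $|z-x(t)|+|\xi(t)|_{z,s}$ over the points $z\in Z$ with $|u_j(z,s)|\leq R(t)$, $1\leq j\leq m$, tends to $0$ as $s\to\infty$. So there is a definable map $z(t,s)$ such that, for each fixed $t$,
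$$z(t,s)\to x(t),\qquad |\xi(t)|_{z(t,s),s}\to0,$$
and the functions $h_j(t,s)=u_j(z(t,s),s)$, $0\leq j\leq m$, are bounded.

By cell decomposition, $z(t,s)$ lies in a single stratum for $t$ in some interval and $s$ large. Lemma \ref{generic} gives a parameter $t$ in this interval for which every $\partial_th_j(t,s)$ is bounded as $s\to\infty$, and $v_s=\partial_tz(t,s)$ tends to $x'(t)$. We have $v_s\in T_{z(t,s)}$ and $\|v_s\|_{z(t,s),s}=\max_j|\partial_th_j(t,s)|$. Therefore
$$|\xi(t)(x'(t))|=\lim_{s\to\infty}|\xi(t)(v_s)|\leq\limsup_{s\to\infty}\,|\xi(t)|_{z(t,s),s}\,\|v_s\|_{z(t,s),s}=0,$$
a contradiction.

Finally let $g\in\mathcal{C}(f)$, with any analytic extension. Since $g$ commutes with $f$ on $Z$, formula \eqref{uj} gives
$$u_j(g(z),s)=\Delta^j(g\circ u_0)(z,s)\quad\text{for } z\in Z .$$
Apply Lemma \ref{chain} with $\Psi=g$, and differentiate the resulting identity along the stratum through $z$. For every $R$ we obtain a constant $C$ with the following property. If $s$ is large and $|u_j(z,s)|\leq R$ for $j\leq m$, then
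\begin{equation}\label{transport}
|u_j(g(z),s)|\leq C\quad(j\leq m),\qquad \|Dg(z)v\|_{g(z),s}\leq C\|v\|_{z,s}\quad(v\in T_z).
\end{equation}
Here we use that $g$ preserves the stratification.

Let $\xi\in\Sigma_{g(x)}$, with sequences $(z_k,s_k)$, and put $y_k=g^{-1}(z_k)$. Then $y_k\to x$, and $u_j(y_k,s_k)$ is bounded by \eqref{transport} applied to $g^{-1}$. By \eqref{transport} applied to $g$,
$$|\xi\circ Dg(y_k)|_{y_k,s_k}\leq C\,|\xi|_{z_k,s_k}\to0 .$$
Thus $\xi\circ Dg(x)\in\Sigma_x$.
\end{proof}

\section{Proof of Theorem \ref{local}}

We keep the notation of section \ref{sec:slow}. Let $K$ be a component of $\Fix(f)$. Suppose that every compact subanalytic subset of $K$ that is invariant by a finite index subgroup of $\mathcal{C}(f)$ has zero Euler characteristic. We must show that $\ind(f,K)=0$. Fix an open neighborhood $U$ of $K$ in $Z$ such that $\overline U\cap\Fix(f)=K$.

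\begin{lem}\label{alpha}
There are a continuous map $\alpha:Z\to(\R^N)^*$ with $|\alpha|\leq1$ and a constant $0<c\leq1$ such that $|\alpha(z)|_{z,s}\geq c$ for all large $s$ and all $z\in\overline U\cap E_m(s)$.
\end{lem}

\begin{proof}
The group $\mathcal{C}(f)$ permutes the finitely many components of $\Fix(f)$, so the stabilizer $\Gamma$ of $K$ has finite index. By Proposition \ref{sigma} we can apply Lemma \ref{strat} to $K$, to the restriction of $\Gamma$ to $K$, and to the part of $\Sigma$ over $K$. We obtain a stratification of $K$, which need not be related to that of $Z$, such that each $\xi\in\Sigma_x$ vanishes on the tangent space of the stratum of $K$ through $x$.

The group $\Gamma$ permutes the strata of $K$, so a finite index subgroup preserves each of them. By our assumption, every closed union of these strata has zero Euler characteristic. Lemma \ref{hopf} provides a rugose field $V$ on $K$ without zeros. Extend it to a continuous map $Z\to\R^N$, rescale it so that $|V|\leq1$, and put $\alpha(z)=\langle V(z),\cdot\,\rangle$. For $x\in K$ we have $\alpha(x)(V(x))>0$, and hence $\alpha(x)\notin\Sigma_x$.

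If no constant $c$ works, there are $s_k\to\infty$ and $z_k\in\overline U\cap E_m(s_k)$ with $|\alpha(z_k)|_{z_k,s_k}\to0$. We can suppose that $z_k$ converges to a point $x$. Since $|f(z_k)-z_k|\leq2\delta(s_k)$, we have $x\in K$. Then $\alpha(x)\in\Sigma_x$, a contradiction.
\end{proof}

In what follows $s_0$ is large and $\delta_0=\delta(s_0)$. Tangent spaces and rugose fields refer again to the stratification of $Z$.

\begin{lem}\label{field}
There is a time dependent field $W(z,s)$ on $Z\times[s_0,s_0+1]$, of the form in Lemma \ref{rugose}$\,(ii)$, such that
\begin{itemize}
\item[$(a)$] $|Du_j(z,s)(W(z,s),1)|<\delta_0/2$ whenever $0\leq j\leq m$ and $z\in E_j(s)$;
\item[$(b)$] $\alpha(z)(W(z,s))>c\,\delta_0/8$ whenever $z\in\overline U\cap E_m(s)$.
\end{itemize}
\end{lem}

\begin{proof}
Fix $(z,s)$, and let $j\leq m$ be the largest index with $z\in E_j(s)$. Lemma \ref{drift} gives $v_1\in T_z$ such that $|Du_i(z,s)(v_1,1)|\leq c\,\delta_0/10$ for $0\leq i\leq j$. In particular $|v_1|\leq c\,\delta_0/10$. If $z\in\overline U\cap E_m(s)$, Lemma \ref{alpha} gives $v_2\in T_z$ with $\|v_2\|_{z,s}\leq1$ and $\alpha(z)(v_2)\geq c$. Otherwise we put $v_2=0$. The vector $v=v_1+\delta_0v_2/4$ satisfies $(a)$ and $(b)$ at $(z,s)$.

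Take a rugose field with value $v$ at $z$. It satisfies $(a)$ and $(b)$ in a neighborhood of $(z,s)$. Indeed the field is continuous and the inequalities are strict, while the sets of pairs $(z,s)$ on which they are required are closed, so that no new requirement appears nearby. At each point the conditions $(a)$ and $(b)$ are convex in $W$. Hence we can glue finitely many of these fields by a smooth partition of unity.
\end{proof}

Let $\varphi_t$, $0\leq t\leq1$, be the isotopy of $Z$ obtained by integrating $W$ from time $s_0$ to time $s_0+t$. By $(a)$ with $j=0$ we have $|W|<\delta_0/2$. So $\varphi_t$ moves every point by at most $\delta_0/2$.

\begin{pro}\label{nosol}
If $s_0$ is large, no point $z\in\overline U$ satisfies $f(z)=\varphi_1(z)$.
\end{pro}

\begin{proof}
Suppose that $z$ is such a point, and write $z_t=\varphi_t(z)$. Since $|f(z)-z|\leq\delta_0/2$, the point $z$ is close to $K$. Hence $z_t\in U$ for all $t$ when $s_0$ is large.

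We show by induction on $0\leq j\leq m$ that
\begin{equation}\label{inE}
|u_i(z,s_0)|\leq\tfrac12\quad(1\leq i\leq j)\qquad\text{and}\qquad z_t\in E_j(s_0+t)\quad(0\leq t\leq1).
\end{equation}
There is nothing to prove for $j=0$. Suppose that \eqref{inE} holds for some $j<m$. By $(a)$, the function $t\mapsto u_j(z_t,s_0+t)$ has derivative of norm less than $\delta_0/2$. As $z_1=f(z)$, we obtain
$$|u_{j+1}(z,s_0)|=\frac{|u_j(z_1,s_0+1)-u_j(z,s_0)|}{\delta_0}\leq\frac12 .$$
As long as $|u_{j+1}(z_t,s_0+t)|\leq2$ we have $z_t\in E_{j+1}(s_0+t)$. Then $(a)$ shows that $u_{j+1}(z_t,s_0+t)$ varies by at most $\delta_0/2$, so its norm stays below $1$. Hence the bound $2$ is never reached, and \eqref{inE} holds for $j+1$.

Therefore $(b)$ holds along the whole trajectory. Let $\omega$ be the modulus of continuity of $\alpha$. For large $s_0$ we get
$$\alpha(z)(f(z)-z)=\int_0^1\alpha(z)\big(W(z_t,s_0+t)\big)\,dt\geq\frac{c\,\delta_0}8-\frac{\omega(\delta_0)\,\delta_0}2\geq\frac{c\,\delta_0}{10}.$$
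Thus $z\in E_m(s_0)$ and $|u_1(z,s_0)|\geq c/10$. This contradicts Lemma \ref{still}.
\end{proof}

We can now finish the proof of Theorem \ref{local}. The displacement $|f(z)-z|$ has a positive lower bound on the boundary of $U$ in $Z$. So for large $s_0$ none of the maps $\varphi_t^{-1}\circ f$ has a fixed point on that boundary. The map $\varphi_1^{-1}\circ f$ has no fixed point in $U$, by Proposition \ref{nosol}. The homotopy invariance of the index gives $\ind(f,K)=0$. \qed

\section{Nilpotent actions}\label{sec:nil}

The next result is the form of Theorem \ref{main} that is suited to induction. Recall that the \emph{Hirsch length} of a finitely generated nilpotent group is the number of infinite factors in a central series with cyclic factors.

\begin{theo}\label{intrinsic}
Let $Z\subset\R^N$ be a compact subanalytic set with $\chi(Z)\neq0$. Every finitely generated nilpotent subgroup $G$ of $\Aut(Z)$ has a finite orbit.
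\end{theo}

\begin{proof}
We argue by induction on the Hirsch length of $G$. If it is zero then $G$ is finite, and $Z$ is not empty. Otherwise $G$ is an infinite finitely generated nilpotent group, so its center contains an element $f$ of infinite order.

We use Fuller's argument. The map $f$ acts invertibly on $H_*(Z;\mathbb{Q})$. By the Cayley-Hamilton theorem, $\Lambda(f^0)=\chi(Z)$ is a linear combination of the numbers $\Lambda(f^k)$ with $k\geq1$. So $\Lambda(f^k)\neq0$ for some $k\geq1$, and some component of $\Fix(f^k)$ has non-zero index.

Since $G\subset\mathcal{C}(f^k)$, Theorem \ref{local} provides a compact subanalytic set $A\subset\Fix(f^k)$ with $\chi(A)\neq0$ that is invariant by a finite index subgroup $G'$ of $G$. The kernel of the restriction map $G'\to\Aut(A)$ contains a non-trivial power of $f$. Hence the image is a finitely generated nilpotent group of smaller Hirsch length. By induction $G'$ has a finite orbit in $A$, and the $G$-orbit of any of its points is finite.
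\end{proof}

\subsection{Proof of Theorem \ref{main}}
If $M$ has boundary we first enlarge it to a manifold without boundary, in which each element of $G$ is defined and analytic near $Z$. Embed this manifold analytically in some $\R^N$ \cite{grauert}. A tubular neighborhood retracts analytically onto it. Composing with the retraction, we see that the elements of $G$ restrict to elements of $\Aut(Z)$. Now apply Theorem \ref{intrinsic}. \qed

\subsection{Proof of Corollary \ref{cor:block}}
Let $A\subset K$ be given by Theorem \ref{local}. A finite index subgroup of $G$ preserves $A$, and it has a finite orbit in $A$ by Theorem \ref{intrinsic}. \qed

\subsection{Proof of Corollary \ref{cor:length}}
By Theorem \ref{main}, a finite index subgroup fixes a point. Since $M$ is connected and the action is analytic, this subgroup embeds in the group of germs at that point, and hence in $\mathrm{Diff}(\mathbb{C}^n,0)$. Martelo and Rib\'on \cite{mr} proved that every nilpotent subgroup of $\mathrm{Diff}(\mathbb{C}^n,0)$ has derived length at most $n$. \qed

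\begin{remark}
Theorem \ref{main} contains the corresponding statement for connected groups. A connected nilpotent Lie group has a dense finitely generated subgroup, and a finite orbit of that subgroup consists of fixed points of the whole group. In particular we recover Bonatti's theorem on closed $4$-manifolds.
\end{remark}

\appendix

\section{Results on o-minimal structures}\label{ap:omin}

The structure $\R_{\rm an,exp}$ is o-minimal \cite{dmm}: a definable subset of $\R$ is a finite union of points and intervals. We use freely the standard consequences, namely definable choice, $C^p$ cell decomposition, and the fact that a definable function of one variable is $C^p$ and monotone near infinity (cf. \cite{vdd,dm}). The same statements hold for subanalytic sets.

We need two further results. The first is the definability of types over the reals, due to Marker and Steinhorn \cite{ms}, applied in $\R_{\rm an}$ to the type of the germ of a definable curve.

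\begin{theo}\label{types}
Let $B\subset\R^p\times\R^q$ be subanalytic and let $c(s)\in\R^q$ be a definable curve. Then the set of $y\in\R^p$ such that $(y,c(s))\in B$ for all large $s$ is subanalytic.
\end{theo}

The second is the valuation inequality for $\R_{\rm an}$ (cf. \cite[\S3]{dmm} and \cite{vdd2}). It says that an elementary extension of $\R_{\rm an}$ generated by $N$ elements has a value group of rational rank at most $N$. Applied inside the field of germs at infinity of definable functions, it reads as follows.

\begin{theo}\label{valuation}
Let $z(s)\in\R^N$ be a definable curve. Let $\ell_0,\ldots,\ell_N$ be subanalytic functions that are defined and non-zero at $z(s)$ for large $s$. Then there are rational numbers $a_0,\ldots,a_N$, not all zero, such that $\prod_i|\ell_i(z(s))|^{a_i}$ stays between two positive constants for large $s$.
\end{theo}

The next lemma is standard and is used in Proposition \ref{sigma}.

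\begin{lem}\label{generic}
Let $h(t,s)\in\R^q$ be a definable map, defined for $t$ in an interval and $s>s(t)$. Suppose that it is bounded as $s\to\infty$ for each $t$, and let $h_\infty(t)$ be its limit. Then there is a subinterval on which $h_\infty$ is $C^1$ and $\partial_th(t,s)\to h_\infty'(t)$ as $s\to\infty$.
\end{lem}

\begin{proof}
By cell decomposition there is a half strip $I\times(s_1,\infty)$ on which $h$ is $C^2$ and every coordinate of $\partial_t^2h$ has constant sign. We can also suppose that $h_\infty$ is $C^1$ on $I$. Up to sign, each coordinate of $h(\cdot,s)$ is a family of convex functions that converges pointwise. The derivatives of such a family converge wherever the limit is differentiable.
\end{proof}

\section{Some examples}\label{ap:ex}

\subsection*{Finite orbits cannot be replaced by fixed points}
The half turns around the three coordinate axes generate an abelian group of analytic diffeomorphisms of $\mathbb{S}^2$ with no global fixed point.

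\subsection*{Nilpotent cannot be replaced by polycyclic}
This is a discrete version of an example of Hirsch and Weinstein \cite{hw}. Let $a$ be a root of modulus one of $t^4-t^3-t^2-t+1$. It is an algebraic unit and not a root of unity. The maps $z\mapsto z+1$ and $z\mapsto az$ of $\mathbb{C}$ generate the polycyclic group $\Z[a]\rtimes\Z$. The action extends analytically to the real projective plane, whose Euler characteristic is $1$. The translation has no periodic point in $\mathbb{C}$, and the rotation has none on the line at infinity. So there is no finite orbit.

\subsection*{A circle of fixed points with non-zero index}
On the torus consider the vector field
$$X=\sin^2y\,\cos x\,\frac{\partial}{\partial x}+\sin^3y\,\sin x\,\frac{\partial}{\partial y}.$$
Let $f$ be its time $t$ map for small $t>0$. The circle $K=\{y=0\}$ is a component of $\Fix(f)$. Along the circles $y=\epsilon$ and $y=-\epsilon$ the field $X$ makes one turn, in opposite directions. Hence $\ind(f,K)=\pm2$, whereas $\chi(K)=0$ and $Df$ is the identity along $K$. The set $A$ of Theorem \ref{local} is then a proper non-empty subset of $K$. Its boundary in $K$ is finite, so the whole centralizer of $f$ has a finite orbit.

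\subsection*{Groups with no faithful analytic action}
Let $\mathcal{N}_k$ be the group of unipotent lower triangular matrices in $\mathrm{GL}(k,\Z)$. All its finite index subgroups have derived length $\lceil\log_2k\rceil$. By Corollary \ref{cor:length}, if $k>2^n$ then $\mathcal{N}_k$ has no faithful analytic action on a closed connected $n$-manifold of non-zero Euler characteristic. In contrast, every $\mathcal{N}_k$ acts faithfully on the plane by compactly supported $C^1$-diffeomorphisms \cite[Appendix B]{frv}, and therefore on every surface.

\end{document}
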